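\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{nonsec}[equation]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\MRn}{\overline{\mathbb{R}}^n}
\newcommand{\Bn}{\mathbb{B}^n}
\newcommand{\cBn}{\overline{\mathbb{B}}^n}
\DeclareMathOperator{\dist}{dist}

\title[Factorization and homogeneity in space domains]
{Factorization and homogeneity for quasiconformal mappings of space domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gehring's factorization problem asks whether every quasiconformal mapping of a domain in $\Rn$ is a finite composition of mappings with dilatation close to one, as it is in the plane. We show that the answer is negative for every $n\ge5$, already for a bilipschitz mapping of a round solid torus. For $n\ge9$ we give two smoothly bounded, bilipschitz equivalent domains between which no mapping can be so factored. We also prove a gap theorem for quasiconformally homogeneous domains in every dimension $n\ge3$. If the homogeneity constant is close to one, then the domain is the image of a conformally homogeneous domain under a homeomorphism of the M\"obius space. Unlike in the plane, the two domains need not be quasiconformally equivalent.
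\end{abstract}

\section{Introduction}

Teichm\"uller's displacement problem asks how far a $K$-quasiconformal self-mapping of a domain can move a point when the boundary stays fixed. M.~Vuorinen and X.~Zhang \cite{vz} obtained bounds for the ball, for convex domains and for bounded domains in $\Rn$, and these bounds tend to zero as $K\to1$. In the plane, information about $K$ close to one has two important uses. First, it can be integrated to give sharp results for all $K$, because every quasiconformal mapping splits into mappings of small dilatation. Q.~Gao's recent proof of Mori's conjecture \cite{gao} is of this kind. Second, it enters the theory of quasiconformal homogeneity \cite{gp,bcmt}. We examine both topics for general domains in space.

Let $f:D\to D'$ be a quasiconformal homeomorphism between domains in $\Rn$. A \emph{$K$-factorization} of $f$ is a representation
$$
f=f_m\circ\dots\circ f_1,
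$$
where each $f_i:D_{i-1}\to D_i$ is a $K$-quasiconformal homeomorphism between domains in $\MRn$. No restriction is placed on $m$ or on the intermediate domains. For $n=2$ the measurable Riemann mapping theorem gives a $K$-factorization for every $K>1$. The question whether this remains true for $n\ge3$ goes back to F.~W.~Gehring \cite{ge}.

Z.-X.~He and J.~Liu \cite{hl} showed that in space the dilatations of the factors cannot always be made to multiply to that of $f$. A.~Fletcher and V.~Markovic \cite{fm} factored the diffeomorphisms of the sphere. Recently B.~B.~McMillan \cite{mc} found homeomorphisms of closed manifolds of dimension at least five which have no factorization of small dilatation, and he left open the case of domains in Euclidean space. Our first theorem settles this case for $n\ge5$. Write
$$
T_n(r)=\{x\in\Rn:\dist(x,S^3)<r\},\qquad 0<r<1,
$$
where $S^3$ is the unit sphere of $\R^4\subset\Rn$.

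\begin{theorem}\label{factor}
For every $n\ge5$ there are a constant $K_n>1$ and a bilipschitz mapping of $T_n(1/2)$ onto a domain in $\Rn$ which has no $K_n$-factorization. The bilipschitz constant can be chosen independent of $n$.
\end{theorem}

One might still hope for a modest gain, such as a $K^\theta$-factorization of every $K$-quasiconformal mapping with a fixed $\theta<1$. This fails too.

\begin{corollary}\label{nogain}
For every $n\ge5$ there is a constant $K_n^*>1$ with the following property. For each $K>K_n^*$ there is a $K$-quasiconformal homeomorphism between domains in $\Rn$ which has no $K'$-factorization with $K'<K_n^*$.
\end{corollary}

In higher dimensions the obstruction can be attached to the domains themselves.

\begin{theorem}\label{pairs}
For every $n\ge9$ there are bounded domains $D,D'\subset\Rn$ with smooth boundaries such that $D$ and $D'$ are bilipschitz equivalent, but no homeomorphism $D\to D'$ has a $K_n$-factorization.
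\end{theorem}

The idea of obstructing factorization by smoothing theory is taken from \cite{mc}, where it is credited to D.~Sullivan. The new step is to realize the obstruction inside $\Rn$. For Theorem \ref{factor} we do this with R.~Lashof's nonsmoothable knot. The proofs are short, but they rest on deep results of geometric topology, which are stated in Section 2.

We next turn to homogeneity. Following Gehring and B.~Palka \cite{gp}, we call a domain $D\subset\MRn$ \emph{$K$-quasiconformally homogeneous} if for all $x,y\in D$ there is a $K$-quasiconformal homeomorphism $f:D\to D$ with $f(x)=y$. The mapping is not required to extend beyond $D$. For $K=1$ we speak of \emph{conformally homogeneous} domains, and in space these are known.

\begin{theorem}\cite{ki}\label{kimelfeld}
Let $n\ge3$. The conformally homogeneous domains in $\MRn$ are $\MRn$, the complements of points, the complements of round $k$-spheres with $0\le k\le n-2$, and the round balls.
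\end{theorem}

The gap problem asks whether a homogeneity constant close to one already forces one of the conformally homogeneous shapes. P.~Bonfert-Taylor, R.~Canary, G.~Martin and E.~Taylor \cite{bcmt} proved this for hyperbolic manifolds of dimension at least three. F.~Kwakkel and Markovic \cite{km} proved it for plane domains. See \cite{bct} for a survey. We treat domains in all higher dimensions.

\begin{theorem}\label{gap}
For every $n\ge3$ there is a constant $K_n'>1$ such that every $K_n'$-quasiconformally homogeneous domain $D\subset\MRn$ is the image of a conformally homogeneous domain under a homeomorphism of $\MRn$.
\end{theorem}

Thus $\partial D$ is empty, or consists of one or two points, or is an unknotted locally flat sphere. The proof also shows that in the last case a M\"obius image of $\partial D$ is Reifenberg flat, with a constant that tends to zero as $K\to1$. In the plane the theorem of Kwakkel and Markovic gives conformal equivalence with a homogeneous domain. In space even quasiconformal equivalence can fail, however close the constant is to one. We show this in Example \ref{rug} by adapting a construction of P.~Tukia.

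Our methods do not decide the factorization problem for the ball, for $\Rn$ itself, or in dimensions three and four. They also do not decide the gap problem for Riemann surfaces of positive genus.

\section{Notation and preliminary results}

We use the terminology of \cite{va}, and we assume throughout that $n\ge3$. The open Euclidean ball with center $x$ and radius $r$ is $B(x,r)$, and $\Bn=B(0,1)$. The unit sphere of $\R^{k+1}\subset\Rn$ is $S^k$, and its images under orthogonal maps are the \emph{great} $k$-spheres. Round balls and round $k$-spheres are the M\"obius images of $\Bn$ and $S^k$. The hyperbolic metric of a round ball $B$ is $\rho_B$. Convergence of compact subsets of $\MRn$ refers to the Hausdorff distance induced by the chordal metric.

We need the following combination of the compactness theorems \cite[Sections 19--21 and 37]{va} with Liouville's theorem \cite{ge62}.

\begin{lemma}\label{compact}
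Let $g_j:G\to\MRn$ be $K_j$-quasiconformal embeddings of a domain $G$, where $K_j\to1$. Suppose that each $g_j$ omits two points whose chordal distance is bounded away from zero, or that all $g_j$ omit $\infty$ and fix two given points of $G$. Then a subsequence converges locally uniformly, either to a constant or to the restriction of a M\"obius transformation.
\end{lemma}

When the limit $g$ is not constant, a degree argument shows that each point of $g(G)$ has a neighborhood contained in $g_j(G)$ for all large $j$.

\begin{lemma}\label{stable}
For every $\delta>0$ there are $K>1$ and $R>3$ with the following property. For each $K$-quasiconformal embedding $g:B(0,R)\to\Rn$ there is a similarity $S$ such that $|S^{-1}(g(x))-x|\le\delta$ for $|x|\le3$.
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples $g_j$ with $K_j\to1$ and $R_j\to\infty$. After composing with similarities, we may assume that they fix $0$ and $e_1$. By Lemma \ref{compact} a subsequence converges locally uniformly in $\Rn$ to a M\"obius transformation which omits $\infty$ there. This limit is a similarity, a contradiction.
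\end{proof}

Smooth approximation of mappings of small dilatation is due to A.~P.~Kopylov \cite{ko}. For bilipschitz mappings see Y.~Shikata \cite{sh}, and for piecewise linear approximation see \cite{mc}. We include a proof of the version we use.

\begin{lemma}\label{smooth}
There is $K_n>1$ such that every $K_n$-quasiconformal homeomorphism $g:D\to D'$ between domains in $\Rn$ is a locally uniform limit of diffeomorphisms of $D$ onto $D'$.
\end{lemma}

\begin{proof}
Fix a smooth even function $\varphi\ge0$ with compact support in $\Bn$ and integral one. Let $\delta\le1/10$ be a small number depending only on $n$, to be specified, and take $K_n$ and $R$ from Lemma \ref{stable}. Given $\varepsilon>0$, use a regularized distance function to choose a smooth $t:D\to(0,\varepsilon)$ with $|\nabla t|\le1/4$ and $B(x,Rt(x))\subset D$ for all $x\in D$. Put
$$
G(x)=\int g(x+t(x)u)\,\varphi(u)\,du .
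$$

For $x\in D$, Lemma \ref{stable} gives a similarity $S$ such that $v=S^{-1}\circ g-\mathrm{id}$ satisfies $|v|\le\delta t(x)$ in $B(x,3t(x))$. If $y\in B(x,t(x))$, then $3/4\le t(y)/t(x)\le5/4$. Since $\varphi$ is even,
$$
S^{-1}(G(y))=y+\int v(z)\,t(y)^{-n}\varphi\Big(\frac{z-y}{t(y)}\Big)\,dz .
$$
The $y$-gradient of the kernel has $L^1$-norm at most $C(n)/t(y)$. Hence the derivative of the integral has norm at most $2C(n)\delta$, and we choose $\delta$ so that this is at most $1/2$. Then $G$ is a smooth embedding of $B(x,t(x))$.

Let $\lambda(x)$ be the radius of $S(B(x,t(x)))$. The bound on $v$ and a degree argument give
\begin{equation}\label{cover}
|G(x)-g(x)|\le\tfrac15\lambda(x),\qquad
B\big(g(x),\tfrac45\lambda(x)\big)\subset g\big(B(x,t(x))\big).
\end{equation}
Suppose that $y\notin B(x,t(x))$ and $x\notin B(y,t(y))$. Then \eqref{cover} yields $|g(x)-g(y)|\ge\frac45\max\{\lambda(x),\lambda(y)\}$, and hence $G(x)\ne G(y)$. So $G$ is injective in $D$.

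By \eqref{cover} we also have $G(x)\in D'$ and $|g^{-1}(G(x))-x|<t(x)$. Consequently $G:D\to D'$ is proper. As it is also open, it is onto. Finally, $G\to g$ locally uniformly as $\varepsilon\to0$.
\end{proof}

Let $M\subset\Rn$ be open, where $n\ge5$, and let $e:M\to\Rn$ be a topological embedding. We call $e$ \emph{smoothable} if the smooth structure that it induces on $M$ is concordant to the standard one. Smooth embeddings are smoothable, and isotopic embeddings induce concordant structures. We use the following results of R.~Kirby and L.~Siebenmann \cite{ks} and of R.~Edwards and Kirby \cite{ek}.

\begin{lemma}\label{top}
Let $e:M\to\Rn$ be as above.
\begin{enumerate}
\item If $e$ is smoothable, then it is isotopic, through homeomorphisms of $M$ onto $e(M)$, to a diffeomorphism.
\item The embedding $e\times\mathrm{id}:M\times\R\to\R^{n+1}$ is smoothable if and only if $e$ is.
\item If $M_0\subset M$ is open and the inclusion is a homotopy equivalence, then $e|M_0$ is smoothable if and only if $e$ is.
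\item If embeddings $e_j$ converge to $e$ locally uniformly, and $M_0$ is open and relatively compact in $M$, then $e_j|M_0$ is isotopic to $e|M_0$ for large $j$.
\end{enumerate}
\end{lemma}

Parts (1) and (2) are the concordance theorem and the product structure theorem of \cite[Essay I]{ks}. Part (3) follows from the natural identification of the concordance classes of smoothings with $[M,\mathrm{TOP}/\mathrm{O}]$, see \cite[Essay IV]{ks}. Part (4) is \cite[Theorem 5.1]{ek}.

\begin{lemma}\label{lashof}
There is a topological embedding $h:S^3\times\R^2\to S^5$ such that no homeomorphism of $S^5$ carries $h(S^3\times\{0\})$ onto a smooth submanifold.
\end{lemma}

The locally flat knot is due to Lashof \cite{la}, see also \cite{cs}. It has a normal bundle by \cite{ks2}, and every plane bundle over $S^3$ is trivial.

\begin{lemma}\cite{su,tv}\label{sullivan}
If $n\ne4$, then every topological embedding of an open subset of $\Rn$ into $\Rn$ is a locally uniform limit of locally bilipschitz embeddings.
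\end{lemma}

A closed set $X\subset\Rn$ is \emph{$(k,\delta,r_0)$-flat} if for all $z\in X$ and $0<r\le r_0$ there is a $k$-plane $P$ through $z$ such that $X\cap B(z,r)$ lies within distance $\delta r$ of $P$, and $P\cap B(z,r)$ lies within distance $\delta r$ of $X$. We need E.~R.~Reifenberg's theorem \cite{re} in its ambient form, for which see \cite[Section 12]{dt}.

\begin{lemma}\label{reif}
Let $1\le k\le n-1$. There is $\delta_0=\delta_0(n)\in(0,1/2)$ such that for every $r_0>0$ there is $\eta>0$ with the following property. If a compact set $X\subset\Rn$ is $(k,\delta_0,r_0)$-flat and its Hausdorff distance from $S^k$ is at most $\eta$, then some homeomorphism of $\Rn$ maps $S^k$ onto $X$.
\end{lemma}

Finally, we fix a normalization. Let $E\subset\MRn$ be a compact set with at least two points, and let $x\notin E$. Choose a M\"obius transformation $M_x$ such that $M_x(x)=\infty$ and the smallest closed ball containing $M_x(E)$ is $\cBn$. It is unique up to an orthogonal map. Put
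$$
E^x=M_x(E),\qquad B_x=M_x^{-1}(\MRn\setminus\cBn).
$$
If $E$ is the complement of a domain $D$, we also write $D^x=M_x(D)$. The smallest ball containing a compact set depends continuously on the set. Therefore $B_x$, and $M_x$ modulo orthogonal maps, depend continuously on the pair $(E,x)$.

Let $\sigma(x)$ be the density of $\rho_{B_x}$ at $x$. This defines a continuous, M\"obius invariant conformal metric on $D$, the metric of R.~Kulkarni and U.~Pinkall \cite{kp}.

\section{Proofs of main results}

Every intermediate domain in a factorization is noncompact. Using auxiliary M\"obius transformations, we may therefore assume that all of them lie in $\Rn$. A composition of locally uniform limits of diffeomorphisms is again such a limit. Thus Lemma \ref{smooth} gives the following statement.

\begin{lemma}\label{limit}
If $f:D\to D'$ has a $K_n$-factorization, then $f$ is a locally uniform limit of diffeomorphisms of $D$ onto $D'$.
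\end{lemma}

\begin{nonsec}{\bf Proof of Theorem \ref{factor}.}
Take $h$ from Lemma \ref{lashof}. After shrinking the tube and identifying it with $T_5(3/4)$, we may regard $h$ as an embedding $T_5(3/4)\to\R^5$ for which the knot $h(S^3)$ is not equivalent to a smooth one.

The embedding $h$ is not smoothable. Indeed, otherwise Lemma \ref{top}(1) and the isotopy extension theorem of \cite{ek} would give a homeomorphism of $S^5$ carrying $h(S^3)$ onto a smooth submanifold.

All inclusions $T_n(r)\subset T_n(r')$ are homotopy equivalences. By Lemma \ref{top}(3) and (4) we conclude:
\begin{itemize}
\item[$(*)$] if embeddings $e_j:T_n(r)\to\Rn$ converge locally uniformly to an embedding $e$, then for large $j$ the embedding $e_j$ is smoothable if and only if $e$ is.
\end{itemize}
By Lemma \ref{sullivan} and $(*)$, there is a locally bilipschitz embedding $h_1:T_5(3/4)\to\R^5$ which is not smoothable. It is $L$-bilipschitz on the compact closure of $T_5(1/2)$ for some $L$.

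For $n\ge5$ we have $T_n(1/2)\subset T_5(1/2)\times\R^{n-5}$. Let $f$ be the restriction of $h_1\times\mathrm{id}$ to $T_n(1/2)$. Then $f$ is $L$-bilipschitz. It is not smoothable by Lemma \ref{top}(2) and (3), because the inclusion of $T_n(1/2)$ in $T_5(3/4)\times\R^{n-5}$ is a homotopy equivalence.

By $(*)$, the mapping $f$ is not a locally uniform limit of diffeomorphisms. By Lemma \ref{limit}, it has no $K_n$-factorization.
\hfill$\Box$
\end{nonsec}

\begin{nonsec}{\bf Proof of Corollary \ref{nogain}.}
Consider the quasiconformal homeomorphisms $D\to D'$ between domains in $\Rn$ which are not locally uniform limits of diffeomorphisms of $D$ onto $D'$. Let $K_n^*$ be the infimum of their maximal dilatations. The preceding proof shows that $K_n^*<\infty$, and Lemma \ref{smooth} shows that $K_n^*\ge K_n>1$.

For $K>K_n^*$ this class contains a $K$-quasiconformal mapping $f$. If $f$ had a $K'$-factorization with $K'<K_n^*$, then each factor would be a locally uniform limit of diffeomorphisms, and so would $f$. This is a contradiction.
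\hfill$\Box$
\end{nonsec}

\begin{nonsec}{\bf Proof of Theorem \ref{pairs}.}
By E.~Brieskorn \cite{br}, the manifold
$$
\Sigma=\{z\in\mathbb{C}^5:\ |z|=1,\ z_1^2+z_2^2+z_3^2+z_4^3+z_5^5=0\}\subset S^9
$$
is a homotopy sphere which is not diffeomorphic to $S^7$. The defining polynomial trivializes its normal bundle. Hence both $\Sigma\times\overline{\mathbb{B}}^2$ and $S^7\times\overline{\mathbb{B}}^2$ embed smoothly in $\R^9$.

Let $m=n-9$. The torus $\mathbb{T}^m$ embeds in $\Rn$ with trivial normal bundle. We thus obtain bounded smooth domains $D,D'\subset\Rn$ whose closures are diffeomorphic to
$$
S^7\times\overline{\mathbb{B}}^2\times\mathbb{T}^m
\quad\text{and}\quad
\Sigma\times\overline{\mathbb{B}}^2\times\mathbb{T}^m,
$$
respectively. By the h-cobordism theorem, $\Sigma$ is obtained by gluing two closed balls along a diffeomorphism of $S^6$. The radial extension of this diffeomorphism gives a bilipschitz homeomorphism $S^7\to\Sigma$. So $D$ and $D'$ are bilipschitz equivalent.

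By Lemma \ref{limit} it suffices to show that $D$ and $D'$ are not diffeomorphic. The argument is a standard one, based on the following facts.
\begin{itemize}
\item Compact manifolds with connected boundaries and diffeomorphic interiors have h-cobordant boundaries.
\item Closed connected manifolds $A$ and $B$ are h-cobordant if $A\times\R$ and $B\times\R$ are diffeomorphic.
\item An h-cobordism of dimension at least six with free abelian fundamental group is a product. This follows from the s-cobordism theorem and the vanishing of the Whitehead group; see \cite{mi}.
\end{itemize}

If $D$ and $D'$ were diffeomorphic, then $S^7\times\mathbb{T}^{m+1}$ and $\Sigma\times\mathbb{T}^{m+1}$ would be diffeomorphic by the first and third facts. Now suppose that $S^7\times\mathbb{T}^j$ and $\Sigma\times\mathbb{T}^j$ are diffeomorphic for some $j\ge1$. After composing with an automorphism of the torus, we may assume that the diffeomorphism induces the identity of $\mathbb{Z}^j$. It then lifts to a diffeomorphism
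$$
S^7\times\mathbb{T}^{j-1}\times\R\to\Sigma\times\mathbb{T}^{j-1}\times\R .
$$
By the second and third facts, $S^7\times\mathbb{T}^{j-1}$ and $\Sigma\times\mathbb{T}^{j-1}$ are diffeomorphic. Induction shows that $\Sigma$ is diffeomorphic to $S^7$, a contradiction.
\hfill$\Box$
\end{nonsec}

For the proof of Theorem \ref{gap} we first identify the limits of almost homogeneous domains.

\begin{lemma}\label{kernel}
Let $D_j$ be $K_j$-quasiconformally homogeneous domains, where $K_j\to1$. Suppose that the complements $E_j$ converge to a set $E$ with at least two points, and let $U$ be a component of $\MRn\setminus E$. Then either $U$ is a round ball, or $E$ is a round $k$-sphere with $0\le k\le n-2$.
\end{lemma}

\begin{proof}
Each compact subset of $U$ lies in $D_j$ for large $j$. Given $x,y\in U$, choose $K_j$-quasiconformal homeomorphisms $f_j:D_j\to D_j$ with $f_j(x)=y$. Both $f_j$ and $f_j^{-1}$ omit $E_j$. By Lemma \ref{compact} we may assume that $f_j\to f$ and $f_j^{-1}\to g$ locally uniformly in $U$. Since $g\circ f$ is the identity near $x$, the limits are mutually inverse M\"obius transformations.

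Each point of $f(U)$ has a neighborhood which lies in $D_j$ for large $j$. Hence $f(U)$ does not meet $E$, and so $f(U)\subset U$. In the same way $g(U)\subset U$, and therefore $f(U)=U$. Thus $U$ is conformally homogeneous. The assertion follows from Theorem \ref{kimelfeld}, because $\partial U\subset E\subset\MRn\setminus U$.
\end{proof}

In the first case of the lemma there might be further components, that is, parts of $D_j$ hidden behind the ball $U$. They are excluded in Step 2 below.

\begin{nonsec}{\bf Proof of Theorem \ref{gap}.}
Suppose that the theorem is false. Then there are $K_j$-quasiconformally homogeneous domains $D_j$, with $K_j\to1$, none of which has the stated form. Their complements $E_j$ have at least three points. We pass to subsequences freely.

\smallskip
\emph{Step 1. All points of $D_j$ see the same model.}
For $0\le k\le n-2$ let $\mathcal{C}_k$ be the family of great $k$-spheres. Let $\mathcal{C}_{n-1}$ be the family of compact sets $E$ with $S^{n-1}\subset E\subset\cBn$. These families are compact, pairwise disjoint and invariant under orthogonal maps.

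Let $x_j\in D_j$, and let $E$ be a limit of the sets $E_j^{x_j}$. The smallest ball containing $E$ is $\cBn$. Lemma \ref{kernel}, applied to the component containing $\infty$, shows that $E$ belongs to one of the families $\mathcal{C}_k$. Hence the distance from $E_j^x$ to $\bigcup_k\mathcal{C}_k$ tends to zero, uniformly in $x\in D_j$.

The set $E_j^x$ depends continuously on $x$, modulo orthogonal maps, and $D_j$ is connected. We may therefore assume that, for one fixed $k$,
\begin{equation}\label{type}
\sup_{x\in D_j}\dist(E_j^x,\mathcal{C}_k)\to0 .
\end{equation}

\smallskip
\emph{Step 2. Uniformly in $x\in D_j$, the Hausdorff distance from $\partial D_j^x$ to the family of great $k$-spheres tends to zero.}
If $k\le n-2$, this follows from \eqref{type}. Indeed, $\partial D_j^x\subset E_j^x$, and each point of the approximating sphere is close both to $E_j^x$ and to $D_j^x$.

Let $k=n-1$, and put $U=\MRn\setminus\cBn$. Let $\sigma_j$ be the metric of $D_j$ defined at the end of Section 2. If $E\in\mathcal{C}_{n-1}$, then $B_y=U$ for every $y\in U$. Thus \eqref{type} has the following consequence:
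\begin{itemize}
\item[$(**)$] if $D_j$ is normalized at any point $x_j\in D_j$, then $B_y\to U$ and $\sigma_j$ converges to the density of $\rho_U$, uniformly for $y$ in compact subsets of $U$.
\end{itemize}
Since $\rho_U$ is complete, it follows that for large $j$ the arcs which start at the base point and have a prescribed bound on their $\sigma_j$-length stay in a fixed compact subset of $U$.

Fix $L>1$, and let $x,y\in D_j$. Join $x$ to $y$ by an arc whose $\sigma_j$-length is within $1/j$ of the infimum. Every subarc has the same property. If the length is less than $L$ and $j$ is large, then $y\in B_x$. Otherwise we divide the arc by points $x=p_0,p_1,\dots,p_m=y$ into subarcs of a common length $\ell\in[L,2L]$.

For large $j$ we have $p_{i+1}\in B_{p_i}$, and the hyperbolic distance between $p_i$ and $p_{i+1}$ in this ball is at least $L/2$. The perpendicular bisector of $p_i$ and $p_{i+1}$ in $B_{p_i}$ lies on a round $(n-1)$-sphere orthogonal to $\partial B_{p_i}$. Let $C_i\subset\MRn$ be the round ball which is bounded by this sphere and contains $p_{i+1}$.

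We claim that $C_{i+1}\subset C_i$ for $0\le i\le m-2$, provided that $j$ exceeds a bound depending only on $L$. If not, choose for infinitely many $j$ a triple $p_i,p_{i+1},p_{i+2}$ for which the inclusion fails, and normalize at $p_i$. By $(**)$ we may assume that the triples converge to points $a,b,c\in U$, that the lengths converge to some $\ell\ge L$, and that $B_{p_{i+1}}\to U$. The subarcs are almost shortest, so
$$
\rho_U(a,b)\le\ell,\qquad \rho_U(b,c)\le\ell,\qquad \rho_U(a,c)\ge2\ell .
$$
Hence $a,b,c$ lie in this order on a hyperbolic line, at consecutive distances $\ell$. The two limiting bisectors are orthogonal to this line at different points. The closure of the limit of $C_{i+1}$ is therefore contained in the limit of $C_i$. This contradiction proves the claim.

It follows that $y\in C_{m-1}\subset C_0$. Now normalize at $x$. The ball $C_0$ is orthogonal to $S^{n-1}$, and the $\rho_U$-distance from $\infty$ to $C_0\cap U$ is at least $L/4$. So the Euclidean diameter of $C_0$ is at most a number $\omega(L)$ which tends to zero as $L\to\infty$. We have shown that, for large $j$ and all $x\in D_j$,
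$$
U\subset D_j^x\subset\MRn\setminus B(0,1-\omega(L)).
$$
Since $L$ is arbitrary, the assertion of Step 2 follows.

\smallskip
\emph{Step 3. The boundary is flat at all small scales.}
Normalize each $D_j$ at one of its points, so that $E_j\subset\cBn$ and $\partial D_j\to S^k$. For $z\in\partial D_j$ and $r>0$ put
$$
\phi_j(z,r)=\frac1r\max_{|y-z|\le r}\dist(y,E_j).
$$
This is a continuous function of $r$ with values in $[0,1]$.

Suppose that $z_j\in\partial D_j$, $r_j\to0$ and $\phi_j(z_j,r_j)\ge1/2$. Put $A_j(y)=(y-z_j)/r_j$. We may assume that $A_j(E_j)$ converges to a set $E$, which contains $0$ and $\infty$. There is a point $y$ with $|y|\le1$ and $\dist(y,E\cap\Rn)\ge1/2$.

The normalizing maps of the domains $A_j(D_j)$ at $y$ may be chosen to converge to a M\"obius transformation. By Step 2, a subsequence of $A_j(\partial D_j)$ converges to a round $k$-sphere. This sphere contains $0$ and $\infty$, so it has the form $P\cup\{\infty\}$, where $P$ is a $k$-plane through $0$.

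Let $V$ be the component of $\Rn\setminus P$ containing $y$. Every compact subset of $V$ lies in $A_j(D_j)$ for large $j$. Moreover, $V$ contains $B(\nu,1)$ for some unit normal $\nu$ of $P$. We conclude that along this subsequence
\begin{equation}\label{blow}
A_j(\partial D_j)\to P\cup\{\infty\}
\qquad\text{and}\qquad
\phi_j(z_j,r_j)\to1 .
\end{equation}

We next show that $\phi_j>1/2$ everywhere when $j$ is large. Moving radially outwards from $z$, we see that
$$
\phi_j(z,r)\ge1-\frac{1-|z|}{r}.
$$
If the assertion failed for infinitely many $j$, continuity would give $z_j$ and $r_j$ with $\phi_j(z_j,r_j)=1/2$. Then $r_j\le2(1-|z_j|)\to0$, which contradicts \eqref{blow}.

Consequently \eqref{blow} holds, along a subsequence, for every choice of $z_j\in\partial D_j$ and $r_j\to0$. The same is true if we start from any subsequence of the domains. Therefore, for each $\delta>0$ there is $r_0>0$ such that $\partial D_j$ is $(k,\delta,r_0)$-flat for all large $j$.

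\smallskip
\emph{Step 4. Conclusion.}
Take $\delta=\delta_0<1/2$, and note that $D_j$ is a component of $\MRn\setminus\partial D_j$.

If $k=0$, flatness implies that distinct points of $\partial D_j$ are at distance at least $r_0$. Since $\partial D_j\to S^0$, the set $E_j$ has exactly two points for large $j$, contrary to our assumption.

If $k\ge1$, then for large $j$ Lemma \ref{reif} gives a homeomorphism of $\Rn$, and hence of $\MRn$, which maps $S^k$ onto $\partial D_j$. It maps a component of $\MRn\setminus S^k$ onto $D_j$, and this component is conformally homogeneous. This is again a contradiction.
\hfill$\Box$
\end{nonsec}

The following example is the product domain of Tukia \cite{tu}, built on a snowflake curve with a small angle.

\begin{example}\label{rug}
For every $K>1$ there is a $K$-quasiconformally homogeneous domain in $\R^3$ which is not quasiconformally equivalent to any conformally homogeneous domain.

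Let $\theta>0$ be small, and define $q$ and $\alpha<1$ by $q=2+2\cos\theta=4^\alpha$. Let $\gamma:[0,1]\to\mathbb{C}$ be the von Koch curve from $0$ to $1$, obtained by repeatedly replacing a segment with four segments of relative length $1/q$ and relative directions $0,\theta,-\theta,0$. Extend $\gamma$ to $\R$ by $\gamma(4s)=q\gamma(s)$ and $\gamma(-s)=-\gamma(s)$.

The chords over consecutive intervals $[m4^j,(m+1)4^j]$ have length $4^{j\alpha}$ and turn by at most $2\theta$. Over each such interval, $\gamma$ differs from the affine parametrization of the chord by $O(\theta)4^{j\alpha}$. Hence for all $x\in\R$ and $r>0$ there is a complex affine map $A$ with $|A'|=r^{\alpha-1}$ such that $|\gamma-A|=O(\theta)r^\alpha$ on $[x-9r,x+9r]$.

Let $\varphi$ be a smooth even function with support in $(-1,1)$ and integral one, and set
$$
\Phi(x+iy)=\int\gamma(x+ys)\big(\varphi(s)-i\varphi'(s)\big)\,ds .
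$$
This formula reproduces complex affine maps. It follows that $|\Phi-A|=O(\theta)r^\alpha$ in the disk $B(x,3r)$. It also follows that $D\Phi=A'+O(\theta)r^{\alpha-1}$ at those points of this disk where $|y|\ge r/2$.

To see that $\Phi$ is injective, take two points, and let $r$ be the largest of their mutual distance and their distances from $\R$. If their mutual distance is at least $r/2$, the first estimate separates their images. Otherwise the second estimate does. The first estimate also shows that $\Phi$ is proper. Thus $\Phi$ is a homeomorphism of $\mathbb{C}$, and it maps the upper half plane onto a domain $\Omega$ bounded by the nonrectifiable curve $\gamma$.

Under the map $(z,w)\mapsto(\Phi(z),w)$, the Euclidean metric of $D=\Omega\times\R$ pulls back to a metric which is within a factor $1+O(\theta)$ of
$$
y^{2\alpha-2}|dz|^2+dw^2 .
$$
The maps $(z,w)\mapsto(az+b,a^\alpha w+c)$, where $a>0$ and $b,c\in\R$, are homotheties of this metric, and they act transitively. Therefore $D$ is $(1+O(\theta))$-quasiconformally homogeneous.

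The domain $D$ is homeomorphic to a ball. By Theorem \ref{kimelfeld}, the only conformally homogeneous domains with this property are the balls and the M\"obius images of $\R^3$. No proper subdomain of $\R^3$ is quasiconformally equivalent to $\R^3$. By J.~V\"ais\"al\"a \cite{va89}, the product $\Omega\times\R$ is quasiconformally equivalent to a ball only if $\Omega$ satisfies an internal chord-arc condition. This condition fails because $\gamma$ is not locally rectifiable.
\end{example}

\end{document}
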